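\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cP{\mathcal{P}}
\def\gen{\mathfrak{g}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Counting closed geodesics by genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count, uniformly in $k$, the closed geodesics on a negatively curved manifold which have length at most $T$ and bound a surface of genus at most $k$. The growth rate rises linearly from $h/2$ to the entropy $h$ as $k\log T/T$ runs from $0$ to $h/4$, and a typical null-homologous geodesic has genus asymptotic to $hT/(4\log T)$. We also obtain weighted versions, and the corresponding results for commutator length in hyperbolic groups.
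\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of negative sectional curvature. We write $X^t:SM\to SM$ for its geodesic flow, $X$ for the generator and $h$ for the topological entropy. Let $\cP$ be the set of oriented closed geodesics, with iterates allowed, and let $\ell(\gamma)$ be the length of $\gamma\in\cP$. Those which are trivial in $H_1(M,\Z)$ form a subset $\cP_0$. The \emph{genus} $\gen(\gamma)$ of $\gamma\in\cP_0$ is the least genus of a compact oriented surface, with connected boundary, which maps to $M$ with boundary $\gamma$. Equivalently, it is the \emph{commutator length} $\cl(g)$ of an element $g\in\pi_1(M)$ representing $\gamma$, i.e.\ the least number of commutators with product $g$. Put
\[
N(T,k)=\#\{\gamma\in\cP_0 : \ell(\gamma)\le T,\ \gen(\gamma)\le k\}.
\]

It is classical that the number of $\gamma\in\cP_0$ with $\ell(\gamma)\le T$ has order $e^{hT}/T^{1+b/2}$, where $b$ is the first Betti number \cite{KS}, \cite{Sh93}. What is known about their genus concerns the two ends of the range. For fixed $k$ and $M$ a hyperbolic surface, Erlandsson and Souto \cite{ES} showed that $N(T,k)$ is asymptotic to a multiple of $T^{6k-4}e^{T/2}$. Park \cite{Park} had earlier counted commutators in free groups, and Chakraborty, Choi and Nag \cite{CCN} have recently studied fixed genus in hyperbolic groups. At the other end, the order of magnitude of the typical genus is given by the following result.

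\begin{theorem}[Calegari and Maher \cite{CM}]\label{th:CM}
Let $G$ be a non-elementary hyperbolic group with a word metric. There are $C,c>0$ such that a uniformly random $g\in[G,G]$ with length in $[n-C,n+C]$ satisfies
\[
C^{-1}n/\log n\le \cl(g)\le Cn/\log n
\]
with probability $1-O(e^{-n^c})$.
\end{theorem}

This leaves open whether the typical genus obeys an asymptotic law, and how many geodesics there are of each intermediate genus. We answer both questions.

\begin{theorem}\label{th:count}
Uniformly for $k\ge1$, as $T\to\infty$,
\begin{equation}\label{eq:coarse}
\log N(T,k)=\min\left\{\frac{hT}{2}+2k\log T,\ hT\right\}+O\left(\frac{T\log\log T}{\log T}\right).
\end{equation}
Furthermore, there is $c>0$ such that, uniformly for $1\le k\le cT/\log T$,
\begin{equation}\label{eq:fine}
\log N(T,k)=\frac{hT}{2}+6k\log T-4k\log k+O(k+\log T).
\end{equation}
\end{theorem}

The two terms of the minimum cross at $k=hT/(4\log T)$, and this turns out to be the typical genus. We prove this with weights. Let $\iota(v)=-v$ be the flip of $SM$. For a H\"older continuous $\varphi:SM\to\R$, write $\varphi^\pm=(\varphi\pm\varphi\circ\iota)/2$, and let $P(\varphi)$ and $\mu_\varphi$ be the pressure and the equilibrium state. Let $\cP(T)$ and $\cP_0(T)$ consist of the elements of $\cP$ and $\cP_0$ with length in $(T,T+1]$. Let $\Pr_{T,\varphi}$ be the probability measure on $\cP_0(T)$ with weights proportional to $\exp\int_\gamma\varphi$.

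\begin{theorem}\label{th:typical}
Let $\varphi:SM\to\R$ be H\"older continuous.
\begin{enumerate}
\item Suppose that $\varphi^-=\omega(X)+L_Xu$, where $\omega$ is a smooth closed $1$-form on $M$ and $u$ is H\"older continuous and $C^1$ along the flow. Then for each $\epsilon>0$ there is $c>0$ such that
\[
\Pr_{T,\varphi}\left(\left|\gen(\gamma)\frac{\log T}{T}-\frac{h(\mu_{\varphi^+})}{4}\right|>\epsilon\right)=O(e^{-T^c}).
\]
\item Otherwise, there is $c>0$ such that $\Pr_{T,\varphi}(\gen(\gamma)<cT)=O(e^{-cT})$.
\end{enumerate}
In particular, a uniformly random $\gamma\in\cP_0(T)$ has genus $(1+o(1))hT/(4\log T)$ with probability tending to $1$.
\end{theorem}

Geodesics of restricted genus also satisfy a variational principle, which determines how they are distributed.

\begin{theorem}\label{th:variational}
Let $\varphi\ge0$ be H\"older continuous and let $k=k(T)\ge1$ satisfy $k\log T/T\to\alpha\in[0,\infty)$. Then
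\[
\lim_{T\to\infty}\frac1T\log\sum_{\substack{\gamma\in\cP_0,\ \ell(\gamma)\le T\\ \gen(\gamma)\le k}}e^{\int_\gamma\varphi}
=\max_m\left(\int\varphi\,dm+\min\left\{h(m),\frac{h(m)}2+2\alpha\right\}\right),
\]
where $m$ runs over the probability measures invariant under $X^t$ and $\iota$. The maximum is attained only at $\mu_{t\varphi^+}$, where $t=1$ if $h(\mu_{\varphi^+})\le4\alpha$, $t=2$ if $h(\mu_{2\varphi^+})\ge4\alpha$, and otherwise $t\in(1,2)$ satisfies $h(\mu_{t\varphi^+})=4\alpha$. The weighted average of the normalised orbital measures of the geodesics in the sum converges weak$^*$ to $\mu_{t\varphi^+}$.
\end{theorem}

These theorems rest on a result for hyperbolic groups, which sharpens Theorem \ref{th:CM}. Let $\mathcal D(G)$ be the set of left-invariant Gromov hyperbolic metrics on $G$ which are quasi-isometric to a word metric. Given $d\in\mathcal D(G)$, we write $|g|=d(e,g)$ and $B_n=\{g:|g|\le n\}$, and we let $h$ denote the exponential growth rate of $\#B_n$.

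\begin{theorem}\label{th:groups}
Let $G$ be a non-elementary hyperbolic group and let $d\in\mathcal D(G)$.
\begin{enumerate}
\item The number of $g\in B_T\cap[G,G]$ with $\cl(g)\le k$ satisfies \eqref{eq:coarse} and \eqref{eq:fine}.
\item For each $\epsilon>0$ there is $c>0$ such that the proportion of $g\in B_n\cap[G,G]$ with $|\cl(g)\log n/n-h/4|>\epsilon$ is $O(e^{-n^c})$.
\end{enumerate}
\end{theorem}

\begin{remark}
For fixed $k$, \eqref{eq:fine} says less than the asymptotic of \cite{ES}; its content is the uniformity in $k$. We do not know whether it persists all the way to the typical genus. We also do not consider \emph{stable} commutator length, for which Calegari and Walker \cite{CW} found the constant $h/6$ in free groups and conjectured it in general.
\end{remark}

Sharp gave two proofs \cite{Sh} of the abelian Liv\v{s}ic theorem of Gogolev and Rodriguez Hertz \cite{GRH}. One proof shows that an extra condition on null-homologous orbits would leave too few of them, since the homological constraint itself costs only a power of $T$. The other identifies the weighted distribution of these orbits as an equilibrium state, and turns an equality of equilibrium states into a cohomological equation. Our treatment of the typical genus resembles the first argument, with conditions on the genus as the extra condition, and in section \ref{sec:weights} we use the second with the flip supplying the other equilibrium state. The pairing of inverse subwords in section \ref{sec:typical} is an idea from \cite{CM}. To get the sharp constant from it, we arrange for the subwords to be exact inverses.

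Section \ref{sec:background} collects what we need about hyperbolic groups. In section \ref{sec:count} we prove Theorems \ref{th:count} and \ref{th:groups}(i), and in section \ref{sec:typical} we prove Theorem \ref{th:groups}(ii). Section \ref{sec:weights} introduces weights and contains the proofs of Theorems \ref{th:typical} and \ref{th:variational}.

\section{Hyperbolic groups and commutators}\label{sec:background}

Fix a non-elementary hyperbolic group $G$, a word length $|\cdot|_w$ and a metric $d\in\mathcal D(G)$, with Gromov product $(\cdot|\cdot)$ based at $e$. Geodesics in $G$ will be word geodesics. The constants $C,c>0$ may change from line to line but never depend on $k$, $n$ or $T$. We use the following facts.

\begin{enumerate}[label=(H\arabic*)]
\item Every geodesic can be parametrised monotonically so that $d$ agrees with the difference of parameters up to a bounded error \cite{BHM}. Lengths of segments refer to this parameter.
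\item We have $\#B_r\asymp e^{hr}$, and so $\#(B_r\setminus B_{r-D})\asymp e^{hr}$ for a large constant $D$. There is a non-atomic Patterson--Sullivan probability measure $\nu$ on $\partial G$. For a large constant $C$, the shadow $\{\eta:(g|\eta)\ge|g|-C\}$ has measure $\asymp e^{-h|g|}$, and the shadows of the elements of $B_r\setminus B_{r-1}$ have bounded overlap \cite{Coo}, \cite{BHM}.
\item On the space $\partial^2G$ of pairs of distinct boundary points there is a $G$-invariant measure $\Lambda=\kappa\,\nu\otimes\nu$ with $\kappa(\xi,\eta)\asymp e^{2h(\xi|\eta)}$ \cite{BF}. By averaging, we may take $\kappa$ to be symmetric.
\item There is $\hat d\in\mathcal D(G)$ such that $\hat\lambda=e^{\hat d/2}$ satisfies
\[
\hat\lambda(x,y)\hat\lambda(u,v)\le\hat\lambda(x,u)\hat\lambda(y,v)+\hat\lambda(x,v)\hat\lambda(y,u)
\]
for all $x,y,u,v\in G$. Its Gromov product $\langle\cdot|\cdot\rangle$ extends continuously to $G\cup\partial G$, where $e^{-\langle\cdot|\cdot\rangle}$ satisfies the triangle inequality. A multiple of a Green metric will do \cite{NS}.
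\item There is a finite set $W\subset G$ such that, for all $x,y\in G$, some $w\in W$ has $|xwy|\ge|x|+|y|-C$. (This is proved for word metrics in \cite{AL}, and follows for $d$ by (H1).)
\end{enumerate}

If $y$ lies on a geodesic from $x$ to $x'$, then (H1) and the four point condition give
\begin{equation}\label{eq:fourpoint}
d(y,z)\le\max\{d(x,z)-d(x,y),\,d(x',z)-d(x',y)\}+C\qquad\forall z\in G.
\end{equation}
The same holds for $\hat d$.

We say that a sequence \emph{follows} a geodesic if its terms are within a uniformly bounded distance of points which occur in order along the geodesic. In that case $d(x_0,x_r)=\sum_i d(x_{i-1},x_i)+O(r)$. A product $z_1\cdots z_s$ is \emph{straight} if the partial products of its periodic repetition follow a geodesic.

\begin{lemma}\label{lem:cones}
There are sets $U_1,U_2,U_3\subset G$ with the following properties.
\begin{enumerate}
\item For all $z\in G$ and all $i,j$, the set $B_CzB_C$ meets $U_i\cap U_j^{-1}$.
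\item If $x\in U_i$ and $x'\in U_j$ with $i\ne j$, then $(x|x')\le C$.
\item If $z_1,\dots,z_s$ are long enough and, for each $a$ modulo $s$, the elements $z_a^{-1}$ and $z_{a+1}$ lie in different sets $U_i$, then $z_1\cdots z_s$ is straight.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $p_1,p_2,p_3$ far along rays to three distinct boundary points. Two applications of (H5) give $x=p_iwzw'p_j^{-1}$ with $|x|\ge|p_i|+|z|+|p_j|-2C$. Hence $(x|p_i)\ge|p_i|-C'$ and $(x^{-1}|p_j)\ge|p_j|-C'$, where $C'$ does not depend on the $p_i$. Set $U_i=\{x:(x|p_i)\ge|p_i|-C'\}$. Then (i) holds, and (ii) follows from hyperbolicity once the $p_i$ are long enough. Part (iii) is then the local-to-global principle for quasi-geodesics \cite{GH}.
\end{proof}

A word is \emph{quadratic} if each of its variables occurs once with exponent $1$ and once with exponent $-1$.

\begin{lemma}\label{lem:norm}
A quadratic word in $r$ variables is a product of at most $r/2$ commutators. There is a subadditive function $\|\cdot\|$ on $G$ which equals $\cl$ on $[G,G]$ and satisfies
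\[
\|g\|\le C|g|,\qquad \|xuy\|\le\|xy\|+1+C|u|.
\]
\end{lemma}

\begin{proof}
Gluing a polygon according to the word gives an oriented surface with $r$ edges, one face and at least one vertex. Its genus is therefore at most $r/2$.

Now let $g\in[G,G]$ be written as a shortest word. Its vector of exponent sums lies in the lattice of abelian relations among the generators. Multiplying by $O(|g|_w)$ words which represent a fixed basis of this lattice, or their inverses, makes all exponent sums zero. The result is a value of a quadratic word of length $O(|g|_w)$, so $\cl(g)\le C_0|g|_w$ for some $C_0$.

For any $g\in G$, let $\|g\|$ be the least value of $k+C_0|v|_w$ over all expressions $g=c_1\cdots c_kv$ in which the $c_i$ are commutators. This equals $\cl(g)$ on $[G,G]$, and it is subadditive because conjugates of commutators are commutators. The last inequality follows from $xuy=xy\,[y^{-1},u]\,u$.
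\end{proof}

For $G=\pi_1(M)$ we fix $o\in\widetilde M$ and take $d(x,y)$ to be the distance from $xo$ to $yo$. Its growth rate is the topological entropy. Every $\gamma\in\cP$ has a representative $g$ whose axis passes within a bounded distance of $o$, and it has $O(\ell(\gamma))$ such representatives. They satisfy $\ell(\gamma)\le|g|\le\ell(\gamma)+C$. A straight product is a representative of this kind.

\section{Proof of Theorem \ref{th:count}}\label{sec:count}

We start by showing that, up to an error of total length $O(k)$, a product of $k$ commutators is read without cancellation around a ribbon graph. In free groups this goes back to Culler \cite{Cul}, and for hyperbolic groups see Ol'shanskii \cite{Ol}. We need the error to be linear in $k$. To achieve this we dominate the surface by a hyperbolic one, as is done for $\mathrm{CAT}(-1)$ targets in \cite{DT}.

\begin{lemma}\label{lem:ribbon}
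For each $k\ge1$ there is a list of at most $C^kk^{2k}$ fixed point free involutions $\pi$, each of a set $\{1,\dots,r\}$ with $r\le12k$, with the following property. If $\cl(g)\le k$ then, for some $\pi$ in the list,
\[
g=y_0x_1y_1\cdots x_ry_r,\qquad x_{\pi(i)}=x_i^{-1},\qquad \sum|x_i|\le|g|+Ck,\qquad\sum|y_i|\le Ck.
\]
\end{lemma}

\begin{proof}
\emph{The hyperbolic surface.} Take a surface of genus $k$ with one boundary circle, and a homomorphism from its fundamental group to $G$ which sends the boundary loop to $g$. Triangulate it with $4k-1$ triangles and a single vertex, which lies on the boundary. The vertices of the universal cover then carry equivariant labels in $G$, and we write $\hat d(x,y)$ for the distance between the labels of $x$ and $y$.

Realise each triangle as an ideal hyperbolic triangle with a horocycle at each vertex, so that the signed distance between the horocycles at $x$ and $y$ is $\hat d(x,y)$. Glue the triangles so that the horocycles match \cite{Pen}. We obtain a complete hyperbolic surface $\Sigma$ of area $(4k-1)\pi$, with one spike and one geodesic boundary line. Its universal cover is a convex subset of $\mathbb H^2$.

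Let $\beta_x$ be the Busemann function which vanishes on the horocycle at the vertex $x$. For $x\ne y$, the signed distance between the horocycles is $\Delta(x,y)=\min(\beta_x+\beta_y)$. For vertices $x,u,y,v$ in cyclic order, $e^{\Delta/2}$ satisfies the relation in (H4) with equality \cite{Pen}. We claim that
\begin{equation}\label{eq:dominate}
\hat d(x,y)\le\Delta(x,y)\qquad\text{for all vertices }x\ne y.
\end{equation}
Equality holds if $xy$ is an edge. Otherwise, let $uv$ be the first edge crossed by the geodesic $xy$. Then $xu$ and $xv$ are edges, while $uy$ and $vy$ cross fewer edges than $xy$ does. Comparing the equality for $\Delta$ with the inequality for $\hat d$ proves \eqref{eq:dominate} by induction.

\smallskip\noindent
\emph{Nearby boundary points.} Put $L=\hat d(e,g)$. Parametrise each boundary line of the cover, running from $x$ to $x'$, by $s=\beta_x=L-\beta_{x'}$. Fix a geodesic from $e$ to $g$ and parametrise it by $[0,L]$, using (H1) for $\hat d$. Translating it by the label of $x$ gives a label to each boundary point with $s\in[0,L]$.

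Suppose that $p$ and $q$ lie on distinct boundary lines, at distance at most $1$, and that $p$ has parameter in $[0,L]$. If $z$ and $z'$ are distinct ends of the lines of $p$ and $q$ respectively, then \eqref{eq:dominate} gives
\begin{equation}\label{eq:ends}
\hat d(z,z')\le\beta_z(p)+\beta_{z'}(q)+1.
\end{equation}
It follows that $\beta_{z'}(q)\ge-1$. This is immediate if $z'$ is also an end of the line of $p$; if not, add \eqref{eq:ends} for the two ends $z$ and use the triangle inequality. So $q$ has parameter in $[-1,L+1]$. If its parameter is in $[0,L]$, then \eqref{eq:ends} also holds when $z=z'$. Applying \eqref{eq:fourpoint} to each of the two lines in turn now shows that the labels of $p$ and $q$ are a bounded distance apart.

\smallskip\noindent
\emph{The ribbon graph.} Let $Y\subset\Sigma$ be the set of points with more than one shortest path to the boundary (cf.\ \cite{BE}). In the cover, $Y$ is the frontier of the Voronoi cells of the boundary lines. So $Y$ is a finite graph with geodesic edges, one of which is a ray going out of the spike. Its vertices have valence at least $3$, and $\Sigma$ retracts onto it along the perpendiculars to the boundary. The Euler characteristic shows that it has at most $6k-1$ edges, including the ray.

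The perpendiculars divide $\partial\Sigma$ into $r\le12k$ consecutive intervals, two for each edge. Let $\pi$ be the resulting pairing. It is determined by $Y$ as a ribbon graph rooted at the ray. Cutting the $2k$ edges outside a spanning tree leaves a rooted plane tree with $O(k)$ edges and $4k$ marked leaves. Hence there are at most $C^k(4k)^{2k}$ possibilities for $\pi$.

Reflection in an edge is an orientation reversing isometry between its two intervals. Let $w(p)$ be the length of the perpendicular from $p\in\partial\Sigma$ to $Y$. By convexity, the set where $w\le1/2$ meets each interval in a subinterval, and its points are within distance $1$ of their reflections. The set where $w>1/2$ has an embedded collar of width $1/2$, so its length is at most $2\,\mathrm{area}(\Sigma)=O(k)$.

In each interval, keep the points $p$ such that $w(p)\le1/2$ and both $p$ and its reflection have parameter in $[0,L]$. By the previous step, we keep all of $[0,L]$ apart from a set of length $O(k)$. Let $x_i$ be the element read along the $i$th interval that we keep, with $x_i=e$ if it is empty, and let the $y_i$ be read along the gaps. Then $x_{\pi(i)}\in B_Cx_i^{-1}B_C$, and we absorb the bounded factors into the $y_i$. The length estimates follow from (H1) and the fact that $d$ and $\hat d$ are quasi-isometric.
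\end{proof}

\begin{proposition}\label{prop:upper}
For $1\le k\le n$, the number of $g\in B_n$ with $\cl(g)\le k$ is at most $C^ke^{hn/2}k^{2k}(n/k)^{6k}$.
\end{proposition}

\begin{proof}
Fix $\pi$ in Lemma \ref{lem:ribbon}. There are at most $6k$ independent $x_i$, of total length at most $n/2+Ck$. The integer parts of their lengths can be chosen in at most $(Cn/k)^{6k}$ ways. By (H2), the elements themselves can then be chosen in at most $C^ke^{hn/2}$ ways. The same reasoning gives at most $C^k$ choices for the $y_i$.
\end{proof}

We have two constructions in the opposite direction. The first works up to the typical genus and will also be used with weights.

\begin{lemma}\label{lem:permute}
Given $D$, there is $C$ with the following property. Let $s=2k-1$ and $r\ge C$, and let $F\subset B_r\setminus B_{r-D}$ have at least $Cs$ elements. Then there are at least $C^{-k}(s\,\#F)^s$ elements $g$ with $\cl(g)\le k$ and $|g|\le2s(r+C)$ which are straight products
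\[
g=x_1\cdots x_s\,y\,x_{\sigma(1)}^{-1}\cdots x_{\sigma(s)}^{-1}\,y^{-1}.
\]
Here $x_i\in B_CFB_C$, $\sigma$ is a permutation and $y$ is a fixed element.
\end{lemma}

\begin{proof}
Lemma \ref{lem:cones} provides a long $y\in U_3\cap U_3^{-1}$ and a set $F'\subset B_CFB_C\cap U_1\cap U_2^{-1}$ with $\#F'\ge c\,\#F\ge2s$. Choose distinct $x_1,\dots,x_s\in F'$ and any $\sigma$. This gives at least $(\#F'/2)^ss!$ different sequences of factors. Each product is straight, and is quadratic in $2k$ variables. Given $g$ and one partial product, the next lies near a geodesic to $g$ at a distance known up to $O(1)$, so there are $O(1)$ possibilities for it. Thus each $g$ arises at most $C^k$ times.
\end{proof}

The second construction uses trivalent graphs, as in \cite{ES}, and shows that Proposition \ref{prop:upper} is sharp.

\begin{lemma}\label{lem:cubic}
There is $c_0>0$ such that, for large $n$ and $1\le k\le c_0n/\log n$, at least $C^{-k}e^{hn/2}k^{2k}(n/k)^{6k-4}$ elements $g\in B_n$ with $\cl(g)\le k$ are straight products.
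\end{lemma}

\begin{proof}
The number of rooted trivalent ribbon graphs of genus $k$ with one boundary circle is
\[
\frac{2(6k-3)!}{12^k\,k!\,(3k-2)!}\ge C^{-k}k^{2k}
\]
\cite{WL}, and each has $E=6k-3$ edges. In each graph, orient the edges and number the half-edges at every vertex $1,2,3$. Put $l=n/(4E)$ and fix a large constant $D$. Assign to the edges multiples $r_a\ge l$ of $D$ with sum $D\lfloor n/(2D)\rfloor$; there are at least $(cn/k)^{E-1}$ ways to do this. If the edge $a$ runs from a half-edge numbered $i$ to one numbered $j$, label it by $x_a\in U_i\cap U_j^{-1}$ with $r_a-D<|x_a|\le r_a$. By Lemma \ref{lem:cones}, there are at least $ce^{hr_a}$ choices. Reading around the boundary from the root gives a straight product $g\in B_n$ with $\cl(g)\le k$. The number of labelled graphs is at least the bound that we want, so it remains to control how often each $g$ occurs.

Fix a large constant $C_1$. Call two segments \emph{alike} if a translate of one is within Hausdorff distance $C_1$ of the other. Call a labelling \emph{generic} if no two disjoint segments of length $l/100$ in the disjoint union of the geodesics $[e,x_a]$ are alike. If two segments are alike, the element read along one determines the element read along the other up to $O(1)$ choices. By (H2), for two given positions this happens in a proportion $O(e^{-hl/100})$ of the labellings. There are $O(n^2)$ pairs of positions and $l\ge\log n/(24c_0)$. So at least half of the labellings are generic if $c_0$ is small.

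Suppose that $g$ comes from a generic labelling. Up to bounded errors, the partial products cut $[e,g]$ into $2E$ \emph{sides}, which are paired by the edges. If $I$ is paired with $I'$, there is $y_I\in G$ which carries $I'$ to $I$, reversing its direction. Independently of the labelling, cut $[e,g]$ into $O(k)$ consecutive segments of length $l/4$. Each side $I$ contains one of them, say $J$. We claim that there are only $O(1)$ elements $y$ such that $y^{-1}J$ runs backwards along $[e,g]$ at distance at most $C$.

For such a $y$, one half $J'$ of $J$ is carried by $y^{-1}$ along a single side. By genericity, this side is $I$ or $I'$. It is not $I$, because a direction reversing correspondence between two subsegments of $I$ of length $l/8$ matches two disjoint subsegments of length $l/100$. Hence $y_Iy^{-1}$ slides $J'$ along $I$, by an amount $t$ which is at most $l/100+O(1)$, again by genericity. If $t$ exceeded a suitable constant, then $y_Iy^{-1}$ would be loxodromic, with $J'$ boundedly close to its axis. Some power of it would then slide a subsegment of $J'$ of length $l/100$ along $J'$ by between $l/50$ and $l/25$. This contradicts genericity if $C_1$ is large. So $y_Iy^{-1}$ moves an endpoint of $J$ by a bounded amount, which proves the claim.

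We can now recover the labelled graph from $g$ by making $C^k$ choices. First choose a segment $J$ in each side, and then choose the elements $y_I$. The geodesics $[e,g]$ and $y_I[e,g]$ run together along $I$. At each end of $I$ they either stop or leave through different sets $U_i$, so they separate within a bounded distance. This determines each partial product up to $O(1)$ choices. Finally, the $y_I$ determine the pairing of the sides, and hence the rooted graph.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:count} and \ref{th:groups}(i)]
Consider group elements first, with $n=T$. Proposition \ref{prop:upper} and Lemma \ref{lem:cubic} give \eqref{eq:fine}.

Let $k\le k_0:=\lfloor hn/(4\log n)\rfloor$ and apply Lemma \ref{lem:permute} with $r=n/(2s)-C$ and $F=B_r\setminus B_{r-D}$. This is permitted because $\#F\ge cn\ge Cs$ for large $n$. It gives at least $C^{-k}e^{hn/2}k^{2k}$ elements. The logarithms of this bound and of the bound in Proposition \ref{prop:upper} are both $hn/2+2k\log n+O(k\log(n/k))$, which gives \eqref{eq:coarse}. For $k>k_0$, use the lower bound at $k_0$ and the upper bound $\#B_n\le Ce^{hn}$.

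For closed geodesics, the upper bounds follow by choosing representatives in $B_{T+C}$. The lower bounds lose only a factor $O(T)$, because all the elements that we constructed are straight products.
\end{proof}

\section{Typical elements}\label{sec:typical}

The aim of this section is to prove the following estimate.

\begin{proposition}\label{prop:typical}
For each $\epsilon>0$ there is $c>0$ such that, for large $n$,
\[
\#\left\{g\in B_n\cap[G,G]:\left|\cl(g)\frac{\log n}{n}-\frac h4\right|>\epsilon\right\}\le e^{hn-n^c}.
\]
\end{proposition}

By Theorem \ref{th:groups}(i), the elements whose commutator length is too small form an exponentially small part of $B_n$. To treat the others, we cut a typical geodesic into blocks of length nearly $h^{-1}\log n$ and pair each block with an inverse. A bounded error at each cut would contribute as much as the main term. We therefore choose the cuts at random, in a way which is exactly symmetric under reversal.

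\begin{lemma}\label{lem:process}
For each $\theta>0$ there is a random sequence $(Z_i)_{i\in\Z}$ in $G$, with $Z_0=e$, having the following properties.
\begin{enumerate}
\item The sequences $(Z_{-i})_i$ and $(Z_j^{-1}Z_{j+i})_i$, for any $j$, have the same law as $(Z_i)_i$.
\item The sequence follows a geodesic, and $\E|Z_1|^2<\infty$. As $i\to\infty$, $Z_i$ converges to a boundary point whose law is at least $c\nu$.
\item There is $K_0$ such that every square integrable function of $(Z_i)_{i\ge K_0}$ has correlation at most $\theta$, in absolute value, with every square integrable function of $(Z_i)_{i\le-K_0}$.
\end{enumerate}
The constants in \textup{(ii)} may depend on $\theta$.
\end{lemma}

\begin{proof}
\emph{Construction.} Choose $R_0$ so that $\nu\{\xi:(\xi|\eta)\le R_0\}\ge1/2$ for all $\eta$, and so that $(\xi|\eta)\le R_0$ whenever $e$ is on a geodesic from $\xi$ to $\eta$. We need a symmetric, compactly supported, H\"older continuous $f\ge0$ on $\partial^2G$ with
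\[
\int f\,d\Lambda=1,\qquad\|f\kappa-1\|_{L^2(\nu\otimes\nu)}\le\theta,\qquad f\ge c_1\ \text{ where }(\xi|\eta)\le R_0,
\]
where $c_1>0$ does not depend on the small number $\theta$. By (H3), $1/\kappa$ is a power of a visual metric multiplied by a function which is bounded above and below. Approximate this function in $L^2$ by a symmetric Lipschitz function with the same bounds, cut off near the diagonal, and normalise. This produces $f$. The marginals of $f\Lambda$ are at least $c_2\nu$, with $c_2>0$ also independent of $\theta$.

For $\zeta=(\xi,\eta)$ and $x\in G$, put $t_\zeta(x)=\langle x|\eta\rangle-\langle x|\xi\rangle$. This is half the difference of two Busemann functions. It changes sign when $\xi$ and $\eta$ are exchanged, and $t_{y\zeta}(yx)=t_\zeta(x)+t_{y\zeta}(y)$. Along a geodesic from $\xi$ to $\eta$, it measures $\hat d$ up to a bounded error. Let $\Pi_\zeta$ be the Poisson process on $G\times\R$ with intensity
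\[
\sum_{x\in G}f(x^{-1}\zeta)\,\delta_x\otimes\mathrm{Unif}[t_\zeta(x)-1,\,t_\zeta(x)+1].
\]
We call the second coordinate time. Choose $\zeta$ with law $f\Lambda$, sample $\Pi_\zeta$, and add a point $(e,\tau)$ with $\tau$ uniform in $[-1,1]$. List the points in order of time, giving the added point the index $0$, and let $Z_i$ be their first coordinates.

The points $x$ with $f(x^{-1}\zeta)>0$ lie boundedly close to a geodesic from $\xi$ to $\eta$, and every vertex of the geodesic has $f(x^{-1}\zeta)\ge c_1$. So a time interval of length $u$ has intensity between $cu-C$ and $Cu+C$. Property (ii) follows.

\smallskip\noindent
\emph{Symmetry.} Exchanging $\xi$ and $\eta$ and reversing time shows that $(Z_{-i})$ has the same law as $(Z_i)$. Next, consider the $G$-invariant measure on triples consisting of $\zeta$, a configuration and a distinguished point of the configuration, given by $\Lambda$, the law of $\Pi_\zeta$ and counting measure. By the Mecke formula \cite{LP}, our probability measure is its restriction to the fundamental domain on which the distinguished point lies over $e$. Moving the distinguished point to its successor preserves the measure and commutes with $G$. This proves (i).

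\smallskip\noindent
\emph{Decorrelation.} Let $P_v$ be the conditional law of $(Z_i)_{i\ge K}$ given $v=(\xi,\eta,\tau)$. We claim that
\begin{equation}\label{eq:tv}
\varepsilon_K:=\sup\int|dP_v-dP_{v'}|\longrightarrow0\qquad\text{as }K\to\infty,
\end{equation}
where $v$ and $v'=(\xi',\eta,\tau')$ have the same $\eta$ and lie over the support of $f$. Shift time by the bounded amounts $\langle\xi|\eta\rangle$ and $\langle\xi'|\eta\rangle$ respectively. Let $x$ be near the ray to $\eta$, with $\hat d(e,x)=u$ large. By (H4), $\langle x|\xi\rangle=\langle\xi|\eta\rangle+O(e^{-u})$, so both shifted times of $x$ equal $\langle x|\eta\rangle+O(e^{-u})$. Also $e^{-\langle x^{-1}\xi|x^{-1}\xi'\rangle}=O(e^{-u})$, and $f$ is H\"older continuous. Hence the two intensities after time $D$ differ by $O(e^{-cD})$ in total variation, and so do the two Poisson processes.

The number $J$ of points between the added point and time $D$ has mean $O(D)$ and is independent of the later points. If $J<K$, then $Z_K$ is the $(K-J)$th point after time $D$. When time is measured by intensity, the $j$th such point arrives at a time with the $\mathrm{Gamma}(j)$ law. Given that time, the law of the sequence from that point onwards does not depend on $j$. For fixed $J$, the total variation distance between $\mathrm{Gamma}(K-J)$ and $\mathrm{Gamma}(K)$ tends to $0$. Choosing $D$ large and then $K$ large proves \eqref{eq:tv}.

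Take $K=K_0$ with $2\varepsilon_K\le\theta^2$. Let $\Phi$ and $\Psi$ be functions of $(Z_i)_{i\ge K}$ and $(Z_i)_{i\le-K}$ respectively, with mean $0$ and variance $1$. By Cauchy--Schwarz,
\[
|\E[\Phi\mid v]-\E[\Phi\mid v']|^2\le\varepsilon_K\big(\E[\Phi^2\mid v]+\E[\Phi^2\mid v']\big).
\]
Take $v'$ to be an independent copy of $v$ given $\eta$. We find that $\E[\Phi\mid v]$ is within $\theta$ in $L^2$ of $\bar\Phi(\eta):=\E[\Phi\mid\eta]$. The same holds for $\Psi$ and $\bar\Psi(\xi):=\E[\Psi\mid\xi]$. Since $\Phi$ and $\Psi$ are independent given $v$,
\[
|\E\,\Phi\Psi|\le2\theta+\left|\int\bar\Psi(\xi)\bar\Phi(\eta)\,f\kappa\,d\nu\,d\nu\right|.
\]
The $L^2(\nu)$ norms of $\bar\Phi$ and $\bar\Psi$ are at most $c_2^{-1/2}$. Replacing $f\kappa$ by $1$ therefore changes the integral by at most $\theta/c_2$, and shows that $\int\bar\Phi\,d\nu$ and $\int\bar\Psi\,d\nu$ have absolute value at most $\theta c_2^{-1/2}$. So $|\E\,\Phi\Psi|\le2\theta+2\theta/c_2$. As $c_2$ does not depend on $\theta$, this proves (iii).
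\end{proof}

For $K\ge K_0$, define the blocks $A_i=Z_{(i-1)K}^{-1}Z_{iK}$. By (i) they form a stationary sequence, and $A_1^{-1}$ has the same law as $Z_{-K}$, hence as $A_1$. The next lemma uses a doubling argument of Ibragimov \cite{Ibr}.

\begin{lemma}\label{lem:variance}
Let $\theta\le1/10$. For all $K\ge K_0$, $j\ge1$ and $q:G\to\R$,
\[
\Var\sum_{i=1}^jq(A_i)\le Cj^{1+2\theta}\,\E\,q(A_1)^2.
\]
Furthermore, there is $a>0$ such that $\E\big(|Z_N|-aN\big)^2\le CN^{8/5}$ for all $N\ge1$.
\end{lemma}

\begin{proof}
Let $V_p$ be the largest standard deviation of the sum for $j\le2^p$. Split a sum of at most $2^{p+1}$ terms in two and move the second part along by two blocks. This changes the standard deviation by at most $4V_0$, and the two parts now have correlation at most $\theta$. Hence $V_{p+1}\le(2+2\theta)^{1/2}V_p+4V_0$, which gives the first statement.

By Lemma \ref{lem:process}(i) and (ii), $\E|Z_N|$ is unbounded and is additive up to a bounded error. So it equals $aN+O(1)$ for some $a>0$. Take $K=\lfloor N^{1/2}\rfloor$, $j=\lfloor N/K\rfloor$ and $q=|\cdot|$. The $L^2$ norm of $|Z_N|-aN$ is then at most $C(j+K+j^{1/2+\theta}K)\le CN^{4/5}$.
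\end{proof}

Write $\mathcal B_n(\epsilon)=\{g\in B_n:\|g\|>(1+\epsilon)hn/(4\log n)\}$, where $\|\cdot\|$ is as in Lemma \ref{lem:norm}.

\begin{lemma}\label{lem:poly}
For each $\epsilon>0$ there is $\beta>0$ such that $\#\mathcal B_n(\epsilon)\le e^{hn}n^{-\beta}$ for large $n$.
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1/10)$ with $(1-\delta)^{-2}<1+\epsilon$, and apply Lemma \ref{lem:process} with $\theta=\delta/4$. Put
\[
R=(1-\delta)h^{-1}\log n,\qquad K=\lfloor(1-\delta)R/a\rfloor,\qquad j=\lfloor n/(aK)\rfloor,
\]
so that $\#B_R\le Cn^{1-\delta}$. For each $x\in G$, fix a factorisation into $r(x)=r(x^{-1})$ elements of $B_R$, where $r(x)=1$ if $x\in B_R$ and $r(x)\le3|x|/R$ otherwise. If $|A_1|>R$ then $|A_1|-aK\ge\delta|A_1|$. So Lemma \ref{lem:variance} gives $\E\,r(A_1)=1+o(1)$ and $\E\,r(A_1)^2\le C$.

For each $i\le j$, toss a fair coin to choose between the factorisation of $A_i$ and the inverse of the factorisation of $A_i^{-1}$. This writes $Z_{jK}$ as a product of elements of $B_R$. Let $n_u$ be the number of factors equal to $u$, and let $m_u$ be the number of these which come from $A_1$. By symmetry, $\E\,n_u=\E\,n_{u^{-1}}$. Conditioning on the blocks and using Lemma \ref{lem:variance}, we have $\Var n_u\le Cj^{1+2\theta}\E\,m_u^2$. Since $\sum_um_u^2\le r(A_1)^2$, Cauchy--Schwarz gives
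\[
\E\sum_{u\in B_R}|n_u-\E\,n_u|\le Cj^{1/2+\theta}(\#B_R)^{1/2}\le Cn^{1-\delta/4}.
\]
By Markov's inequality and Lemma \ref{lem:variance}, outside an event of probability $O(n^{-\delta/8})$ we have both
\[
\sum_u|n_u-\E\,n_u|\le n^{1-\delta/8}\qquad\text{and}\qquad\big||Z_{jK}|-n\big|\le n^{9/10}.
\]

When these hold, there are $(1+o(1))j$ factors. All but $O(n^{1-\delta/8})$ of them can be grouped into pairs $u,u^{-1}$. (Each $u$ with $u^2=e$ leaves at most one factor over.) Deleting the unpaired factors leaves a quadratic word in at most $(1+o(1))j/2$ variables. By Lemma \ref{lem:norm},
\[
\|Z_{jK}\|\le(1+o(1))\frac j4+O(n^{1-\delta/8}\log n)=\frac{1+o(1)}{(1-\delta)^2}\,\frac{hn}{4\log n}.
\]
If $n-1<|g|\le n$ and $\lim Z_i$ is in the shadow of $g$, then $d(g,Z_{jK})=O(n^{9/10})$, and so $g\notin\mathcal B_n(\epsilon)$. Thus the shadows of the elements of $\mathcal B_n(\epsilon)\setminus B_{n-1}$ have union of $\nu$-measure $O(n^{-\delta/8})$. By (H2), there are $O(e^{hn}n^{-\delta/8})$ such elements. Summing over radii between $n/2$ and $n$, and using $\#B_{n/2}\le Ce^{hn/2}$, finishes the proof.
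\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:typical}]
Take $\beta<1$ as in Lemma \ref{lem:poly}, and let $0<\rho<\beta/4$. Put $J=\lceil n^\rho\rceil$, $p=\lceil J^{1/2}\rceil$ and $n'=n/J+C$. Cut a geodesic from $e$ to $g\in B_n$ into $J$ pieces of equal length, so that each lies in $B_{n'}$. If fewer than $p$ pieces lie in $\mathcal B_{n'}(\epsilon)$, then subadditivity gives
\[
\|g\|\le J(1+\epsilon)\frac{hn'}{4\log n'}+Cpn'=\frac{1+\epsilon+o(1)}{1-\rho}\,\frac{hn}{4\log n}.
\]
Otherwise, choose $p$ such pieces and merge the remaining ones into $p+1$ elements. By (H2), the number of possible $g$ is at most
\[
J^pC^pe^{hn}(n')^{-\beta p}\le e^{hn-p}
\]
for large $n$. Since $\epsilon$ and $\rho$ can be arbitrarily small and $\|g\|=\cl(g)$ on $[G,G]$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:groups}(ii)]
It is enough to show that the homological constraint costs only a power of $n$. Let $b$ be the rank of $G/[G,G]$. The elements of $B_{n/2-C}\setminus B_{n/2-C-D}$ have $O(n^b)$ images in this group. By Cauchy--Schwarz, at least $ce^{hn}n^{-b}$ pairs $u,v$ of them have the same image. For each pair, choose $w\in W$ with $|uwv^{-1}|\ge|u|+|v|-C$ and put $g=uwv^{-1}w^{-1}\in B_n\cap[G,G]$. Then $u$ is boundedly close to the midpoint of $[e,g]$, so each $g$ arises $O(1)$ times. Hence $\#(B_n\cap[G,G])\ge ce^{hn}n^{-b}$.
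\end{proof}

\section{Weighted closed geodesics}\label{sec:weights}

We return to $G=\pi_1(M)$. All functions on $SM$ in this section are H\"older continuous. Equilibrium states have positive entropy, and $\mu_\varphi=\mu_\psi$ if and only if $\varphi-\psi$ is cohomologous to a constant (see section 2 of \cite{Sh}). The flip conjugates the flow to its inverse, so $\mu_{\varphi\circ\iota}=\iota_*\mu_\varphi$.

We have $\sum_{\gamma\in\cP(T)}e^{\int_\gamma\varphi}=e^{P(\varphi)T+o(T)}$ \cite{Par}. Since pressure is differentiable, this gives the following large deviation estimate \cite{Kif}. For all $\chi$ and $\epsilon>0$ there is $c>0$ such that
\begin{equation}\label{eq:ld}
\sum_{\substack{\gamma\in\cP(T)\\|\ell(\gamma)^{-1}\int_\gamma\chi-\int\chi\,d\mu_\varphi|>\epsilon}}e^{\int_\gamma\varphi}=O\big(e^{(P(\varphi)-c)T}\big).
\end{equation}

Let $\beta(\varphi)$ be the minimum of $P(\varphi+\omega(X))$ over closed $1$-forms $\omega$ on $M$. The weighted sum over the rationally null-homologous prime geodesics in $\cP(T)$ has order $e^{\beta(\varphi)T}/T^{1+b/2}$ (Theorem 6.1 of \cite{CS}, or \cite{Par} if $b=0$). Consequently
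\begin{equation}\label{eq:null}
\sum_{\gamma\in\cP_0(T)}e^{\int_\gamma\varphi}\ge e^{\beta(\varphi)T}T^{-C}\qquad\text{for large }T.
\end{equation}
To allow for torsion here, apply the result to a finite cover whose deck group is the torsion summand of $H_1(M,\Z)$. Rationally null-homologous geodesics in the cover project into $\cP_0$. Convexity and averaging over the deck group show that $\beta(\varphi)$ is unchanged.

Write $\varphi[g]$ for the integral of $\varphi$ along the segment from $o$ to $go$. Moving the ends of a segment by a bounded amount changes such an integral by a bounded amount \cite{PPS}. So $\varphi[\cdot]$ is additive over straight products up to $O(1)$ for each factor. Also $\int_\gamma\varphi=\varphi[g]+O(1)$ for a representative $g$ whose axis passes near $o$. We always use such representatives.

\begin{lemma}\label{lem:parity}
\begin{enumerate}
\item If $\chi\circ\iota=-\chi$ then $|\int_\gamma\chi|\le C\gen(\gamma)$ for all $\gamma\in\cP_0$.
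\item If $\psi\circ\iota=\psi$ and $P(\psi)=0$ then there is a metric in $\mathcal D(G)$, with growth rate $1$, whose length function is $|g|_\psi=-\psi[g]+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), we have $\chi[g^{-1}]=-\chi[g]$, and thinness of triangles gives $\chi[gg']=\chi[g]+\chi[g']+O(1)$. So $\chi[g]=O(k)$ for a product of $k$ commutators.

In (ii), every invariant measure gives $\psi$ a negative integral, because $P(\psi)=0$ and $h(\mu_\psi)>0$. By compactness, $-\psi[g]\ge c|g|-C$. The function $-\psi[x^{-1}y]$ is symmetric, and by thinness of triangles it satisfies the triangle inequality up to a constant. Adding a large constant off the diagonal gives a metric which is quasi-isometric to $d$. It is additive along geodesics up to a constant, and hence hyperbolic \cite{BHM}. The series $\sum_ge^{s\psi[g]}$ converges if $P(s\psi)<0$ and diverges if $P(s\psi)>0$ \cite{PPS}. So the growth rate is $1$.
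\end{proof}

\begin{proof}[Proof of Theorem \ref{th:typical}]
Choose $\omega$ with $P(\varphi+\omega(X))=\beta(\varphi)$ and put $\mu=\mu_{\varphi+\omega(X)}$. Adding $\omega(X)$ does not change the weights on $\cP_0$. So \eqref{eq:ld} and \eqref{eq:null} give, for all $\chi$ and $\epsilon>0$,
\begin{equation}\label{eq:ldnull}
\Pr_{T,\varphi}\left(\left|\frac1{\ell(\gamma)}\int_\gamma\chi-\int\chi\,d\mu\right|>\epsilon\right)=O(e^{-cT}).
\end{equation}

Suppose that $\iota_*\mu=\mu$. Then $\varphi+\omega(X)$ and $\varphi\circ\iota-\omega(X)$ have the same equilibrium state, so $\varphi^-+\omega(X)$ is cohomologous to a constant. Integrating against $\mu$ shows that the constant is zero, and we are in case (i). In case (ii), therefore, $\iota_*\mu\ne\mu$, and some $\chi$ with $\chi\circ\iota=-\chi$ has $\int\chi\,d\mu>0$. The conclusion of (ii) follows from \eqref{eq:ldnull} and Lemma \ref{lem:parity}(i).

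In case (i), we may replace $\varphi$ by $\psi=\varphi^+-P(\varphi^+)$. This changes the weights on $\cP_0(T)$ by a common factor, up to a bounded multiplicative error. The function $\omega\mapsto P(\psi+\omega(X))$ is convex and even, so $\beta(\psi)=0$ and we may take $\mu=\mu_{\varphi^+}$. Let $g$ represent $\gamma$. Since $\int\psi\,d\mu=-h(\mu)$, \eqref{eq:ldnull} shows that $|g|_\psi$ is within $\epsilon T$ of $h(\mu)T$ with probability $1-O(e^{-cT})$. By \eqref{eq:null}, each $\gamma$ has probability at most $CT^Ce^{-|g|_\psi}$.

Now apply Proposition \ref{prop:typical} to the metric of Lemma \ref{lem:parity}(ii). For each integer $L$, the geodesics with $L-1<|g|_\psi\le L$ and $|\gen(\gamma)\log L/L-1/4|>\epsilon$ have total probability at most $CT^Ce^{-L^c}$. Summing over the $L$ within $\epsilon T+1$ of $h(\mu)T$, and letting $\epsilon$ be small, proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:variational}]
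Write $S_T(\varphi)$ for the sum and $R_\alpha(\varphi)$ for the maximum. A number $t$ as in the statement exists because $h(\mu_{t\varphi^+})$ is continuous in $t$. Put $\mu=\mu_{t\varphi^+}$, which is invariant under $\iota$. For $x,y\in\R$, the minimum of $x$ and $x/2+2y$ is at most their convex combination with weights $2/t-1$ and $2-2/t$. That is,
\begin{equation}\label{eq:interp}
\min\{x,\,x/2+2y\}\le x/t+4y(1-1/t).
\end{equation}
By the choice of $t$, equality holds when $x=h(\mu)$ and $y=\alpha$. The variational principle for $t\varphi^+$ now shows that $\mu$ is the unique maximiser, and that
\[
R_\alpha(\varphi)=P(t\varphi^+)/t+4\alpha(1-1/t).
\]

\smallskip\noindent
\emph{The upper bound.} Put $\psi=t\varphi^+-P(t\varphi^+)$. If $g$ represents a geodesic in the sum, then $|g|_\psi\le CT$. By Lemma \ref{lem:parity} and the fact that $P(t\varphi^+)\ge0$,
\[
\int_\gamma\varphi\le\frac{P(t\varphi^+)T-|g|_\psi}{t}+O(k).
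\]
By Proposition \ref{prop:upper} and (H2), the number of $g$ with $\cl(g)\le k$ and $|g|_\psi\le L\le CT$ is at most $\exp(\min\{L,L/2+2\alpha T\}+o(T))$. Applying \eqref{eq:interp} and summing over integers $L$ gives $\log S_T(\varphi)\le R_\alpha(\varphi)T+o(T)$.

\smallskip\noindent
\emph{The lower bound.} Fix a small $\epsilon>0$ and apply \eqref{eq:ld} to $t\varphi^+$. For large $r$, at least $e^{(h(\mu)-3\epsilon)r}$ geodesics in $\cP(r-C)$ have $\varphi^+$-average within $\epsilon$ of $\int\varphi\,d\mu$. Let $F\subset B_r$ be a set of representatives of them. Apply Lemma \ref{lem:permute} with genus
\[
k'=\min\left\{k,\left\lfloor\frac{(h(\mu)-4\epsilon)T}{4\log T}\right\rfloor\right\},\qquad s=2k'-1,\qquad r=\frac T{2s}-C.
\]
This is permitted because $\#F\ge T$ for large $T$. We obtain at least
\[
\exp\left(\frac{h(\mu)-3\epsilon}2\,T+\min\left\{2\alpha,\frac{h(\mu)-4\epsilon}2\right\}T-o(T)\right)
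\]
geodesics in the sum. Since $\varphi[x]+\varphi[x^{-1}]=2\varphi^+[x]$, each of them has $\int_\gamma\varphi\ge(\int\varphi\,d\mu-\epsilon)T-o(T)$. Letting $\epsilon\to0$ gives $\log S_T(\varphi)\ge R_\alpha(\varphi)T-o(T)$.

\smallskip\noindent
\emph{Equidistribution.} Let $\E_T$ denote the weighted average. For $\delta>0$, the geodesics with $\ell(\gamma)\le(1-\delta)T$ contribute to $S_T(\varphi)$ with growth rate $(1-\delta)R_{\alpha/(1-\delta)}(\varphi)$. This is strictly less than $R_\alpha(\varphi)$, because $\varphi\ge0$ and the maximiser has positive entropy. So $\ell(\gamma)/T\to1$ in probability. For $\chi\ge0$ and $\epsilon>0$, Jensen's inequality now gives
\[
\limsup_{T\to\infty}\E_T\left[\frac1{\ell(\gamma)}\int_\gamma\chi\right]\le\frac{R_\alpha(\varphi+\epsilon\chi)-R_\alpha(\varphi)}{\epsilon}.
\]
As $\epsilon\to0$, the right hand side tends to $\int\chi\,d\mu$, since entropy is upper semicontinuous and the maximiser is unique. Applying this to $\|\chi\|_\infty-\chi$ as well gives the required convergence.
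\end{proof}

\begin{remark}
For geodesic flows, Theorem \ref{th:variational} shows that the hypothesis of the abelian Liv\v{s}ic theorem need only be checked in genus one. Suppose that $\int_\gamma f=0$ whenever $\gen(\gamma)=1$. Following \cite{Sh}, compare the weights $\|f\|_\infty$ and $\|f\|_\infty+f$, with $k=1$. The averages coincide, so $\mu_0=\mu_{2f^+}$. Also $\int f\,d\mu_0=0$, so $f^+$ is a coboundary. The periods of $f$ are therefore those of $f^-$, which define a homogeneous quasimorphism vanishing on commutators. Such a quasimorphism is a homomorphism \cite{Bav}. The periods are thus those of a closed $1$-form $\omega$, and Liv\v{s}ic's theorem gives $f=\omega(X)+L_Xu$.
\end{remark}

\end{document}
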